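\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\BP}{\mathbb P}
\newcommand{\CO}{\mathcal O}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CR}{\mathcal R}
\newcommand{\CU}{\mathcal U}
\newcommand{\Mbar}{\overline{M}}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}

\title[Curves with Many Moduli]{Moduli Spaces of Curves on Projective Varieties beyond the Brill--Noether Range}
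\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study families of genus $g$ curves on an arbitrary smooth projective $n$-fold whose image in $M_g$ has codimension at most $\beta g$, where $\beta>0$ depends only on $n$. We prove that such a family is generically unobstructed once its members pass through $m(n)$ general points. This determines the dimension of every component of the Kontsevich space in this range, up to an error depending only on $n$ and with no assumption on the degree. We give applications to del Pezzo manifolds and to Geometric Manin's Conjecture for complete intersections.
\end{abstract}
\maketitle

\section{Introduction}\label{section: intro}

A classification of the families of curves on a variety $X$ begins by deciding which of them are obstructed. Feng and Okamura \cite{FO26} do this for genus one curves on quartic and quintic del Pezzo threefolds, and Lehmann, Riedl and Tanimoto \cite{LRT25} treat all Fano varieties when the degree is large compared to the genus. For smaller degrees the question belongs to Brill--Noether theory. For still smaller degrees, the curves that map to $X$ fill only a proper subvariety of $M_g$. In this paper we answer the question for every target and every degree, provided that the codimension of this subvariety is at most a small multiple of $g$. The ground field is $\BC$, and $g\geqslant 2$.

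Let $M_g(X)$ be the open part of the Kontsevich space parametrizing non-constant maps $f\colon C\to X$ with $C$ smooth of genus $g$. We call $f$ \textit{unobstructed} if its normal sheaf satisfies $H^1(C,N_f)=0$. In that case $M_g(X)$ is smooth at $[f]$ of the expected dimension
\[
\chi(N_f)=-K_X\cdot C+(3-\dim X)(g-1).
\]
The \textit{defect} $\delta(M)$ of an irreducible family $M$ is the codimension of its image in $M_g$. Our first result says that a component of small defect is accounted for, up to a bounded number of parameters, by unobstructed curves on a subvariety.

\begin{theorem}\label{structure}
For every $n$ there are constants $\beta>0$ and $c$ with the following property. Let $X$ be a smooth projective $n$-fold, and let $M$ be an irreducible component of $M_g(X)$ with $\delta(M)\leqslant\beta g$. Then a general point of $M$ lies on an irreducible subfamily $M'$ of codimension at most $c$, sweeping out a subvariety $Y\subset X$, such that for every resolution $\widetilde Y\to Y$:
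\begin{enumerate}[(i)]
\item the general member of $M'$ lifts to an unobstructed map $C\to\widetilde Y$;
\item $0\leqslant \dim M-\bigl(-K_{\widetilde Y}\cdot C+(3-\dim Y)(g-1)\bigr)\leqslant c$;
\item if $g\geqslant c$, then $\widetilde Y$ is rationally connected.
\end{enumerate}
Apart from the left inequality in (ii), the same holds for every irreducible closed subset $M\subset M_g(X)$ with $\delta(M)\leqslant\beta g$.
\end{theorem}

If $Y=X$, then (i) says that the component $M$ is generically smooth of the expected dimension. We deduce Theorem \ref{structure} from the following vanishing theorem, which is the main result of the paper.

\begin{theorem}\label{main}
For every $n$ there are constants $\beta_0>0$ and $m$ with the following property. Let $X$ be a smooth projective variety of dimension at most $n$. If a family $M$ of genus $g$ curves on $X$ passes through $m$ general points and $\delta(M)\leqslant\beta_0g$, then its general member $f\colon C\to X$ satisfies
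\[
H^1(C,N_f)=0\qquad\text{and}\qquad h^1(C,f^*T_X)\leqslant\delta(M).
\]
\end{theorem}

The constants do not depend on $X$, on the degree or on the genus. Neither hypothesis can be dropped. Covers of lines on a del Pezzo threefold can have defect zero, and they are obstructed. Hyperplane sections of a K3 surface of genus $g$ pass through $g$ general points, and they are obstructed too.

The defect enters through a Brill--Noether bound for vector bundles which remains valid on subvarieties of $M_g$ of linear codimension.

\begin{theorem}\label{bundles}
For every $\epsilon>0$ and $R\geqslant1$ there are $\beta_1>0$ and $g_1$ with the following property. Let $g\geqslant g_1$, and let $C$ be a general member of any subvariety of $M_g$ of codimension at most $\beta_1g$. Then every vector bundle $\CE$ on $C$ with $\rk\CE\leqslant R$ and $\mu^{\max}(\CE)\leqslant g-1$ satisfies $h^0(C,\CE)\leqslant\epsilon g\rk\CE$.
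\end{theorem}

\subsection{Geometric Manin's Conjecture}

Geometric Manin's Conjecture \cite{LT19,LRT25} attributes families of curves of excess dimension to subvarieties on which the following invariant is large.

\begin{definition}
Let $Y$ be a projective variety of positive dimension, $\phi\colon\widetilde Y\to Y$ a resolution, and $H$ a big and nef divisor on $Y$. The $a$-\textit{invariant} $a(Y,H)$ is the least $t\in\BR$ for which $K_{\widetilde Y}+t\phi^*H$ is pseudo-effective.
\end{definition}

The curves in Theorem \ref{structure} cover $\widetilde Y$, so they have non-negative degree on pseudo-effective divisors. If $H$ is ample on $X$ and $e=H\cdot C$, we obtain
\begin{equation}\label{eq: fujita}
\dim M\leqslant a(Y,H)\,e+(3-\dim Y)(g-1)+c.
\end{equation}
Here the coefficient of $g$ is explicit and the error is uniform, so the bound is useful even when $e$ is comparable to $g$. We first apply it to the varieties of \cite{FO26} and their higher dimensional analogues.

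\begin{corollary}\label{delPezzo}
Let $X$ be a smooth $n$-fold with $-K_X=(n-1)H$ and $H$ ample. Let $g$ be large in terms of $n$, and let $M$ be a component of $M_g(X)$ with $\delta(M)\leqslant\beta g$.
\begin{itemize}
\item Either $M$ is generically smooth of the expected dimension, or its general member lies on a subvariety $Y\neq X$ with $a(Y,H)>\dim Y-1$.
\item If $n=3$ and $H^3\in\{4,5\}$, then either $M$ is generically smooth of dimension $2e$, or it parametrizes covers of rational curves.
\end{itemize}
\end{corollary}

The pairs $(Y,H)$ in the first statement are rational curves or appear in a short list due to Fujita and H\"oring; see \cite[Theorem 2.15]{FO26}.

The conjecture also predicts irreducibility. Let $X$ be a smooth Fano complete intersection of dimension $n\geqslant3$, with hyperplane class $H$ and $-K_X=\iota H$. Put $a^+(Y)=\max\{a(Y,H),1\}$, and put $a^+(Y)=1$ if $Y$ is a point. Assume that $\iota\geqslant3$, that $a^+(Y)<\iota$ for all subvarieties $Y\neq X$, and that
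\[
\tau=\sup_{Y\neq X}\ \frac{n-\dim Y}{\iota-a^+(Y)}
\]
is finite. These assumptions hold for a general hypersurface of index at least $3$, by \cite{JLR26} and the discreteness of $a$-invariants \cite{HL20}.

\begin{corollary}\label{irreducible}
For such $X$ there is a constant $c'$ with the following property. For all $g$ and all $e\geqslant\max\{2g-1,\tau g+c'\}$, the space $\Mor(C,X,e)$ of degree $e$ maps from a general curve of genus $g$ is irreducible and normal of dimension $\iota e+n(1-g)$.
\end{corollary}

For a cubic fourfold containing no plane, the list just cited gives $\tau=3$. This slope is optimal: for $2g-1\leqslant e\leqslant3g$, covers of lines form a family of dimension $2e-g+5$, which exceeds the expected dimension $3e-4g+4$.

We do not count the unobstructed components in the whole range of Theorem \ref{structure}. Also, our $\beta$ is very small, and we do not know its optimal value.

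\subsection{Previous works}

For maps from a general curve to $\BP^n$, unobstructedness is the subject of the Brill--Noether and Gieseker--Petri theorems \cite{GH80,Gie82}. The expectation that components of the Hilbert scheme of $\BP^n$ still have the expected dimension when their defect is small relative to $g$ is discussed in \cite[Chapter 1]{HM98}. Theorem \ref{main} establishes a form of this expectation for all targets.

On surfaces the normal sheaf has rank one, and the method of Arbarello and Cornalba \cite{AC81} applies; see \cite{CL25}. In higher dimension, unobstructed maps from a general curve are constructed for blow-ups of projective space in \cite{CL26} and for quadrics in \cite{Lia26}. The results of \cite{LRT25,JLR26} apply to every curve, but their freeness statements require large degree. For general hypersurfaces of index at least $3$, the bound in \cite{JLR26} is quadratic in $g$.

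Several ingredients of the proof are borrowed. Lemma \ref{bergman} is an instance of the limit multiplicity estimate of DeGeorge and Wallach \cite{DW78}, and injectivity radius was related to linear series by Hwang and To \cite{HT12}. Degeneration to curves with many tails goes back to Eisenbud and Harris \cite{EH83}. Lemma \ref{algebraic} is the algebraicity argument of \cite{Har68,BM16,Bos01}.

\smallskip
\noindent\textbf{Leitfaden. }
Section \ref{section: prelim} contains the facts we need about vector bundles and families of curves. In Section \ref{section: tails} we show that a subvariety of $\Mbar_g$ of small codimension contains a curve made up almost entirely of general tails, and we deduce Theorem \ref{bundles}. In Section \ref{section: obstructed} we view an obstruction as a contact form and bound the number of conditions it imposes on the family. The remaining statements of the introduction are proved in Section \ref{section: components}.

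\section{Preliminaries}\label{section: prelim}

Moduli spaces are regarded as Deligne--Mumford stacks. We often use the following fact: under a morphism from an irreducible space to a smooth one, every component of the preimage of a subvariety of codimension $\kappa$ has codimension at most $\kappa$.

\subsection{Vector bundles on curves}

We write $\mu^{\max}$ and $\mu^{\min}$ for the extreme slopes of the Harder--Narasimhan filtration. If $\mu^{\max}(\CE)<d$ for an integer $d\geqslant0$, then twisting down by $d$ points shows that $h^0(\CE)\leqslant d\rk\CE$.

Say that a smooth curve of genus $g$ has \textit{property} $P(\epsilon,R)$ if it satisfies the conclusion of Theorem \ref{bundles}. It suffices to test the property on stable bundles of slope between $0$ and $g-1$. Those of rank at most $R$ form a bounded family, so the curves failing $P(\epsilon,R)$ form a constructible subset of $M_g$.

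\begin{lemma}\label{bergman}
For every $\eta>0$ and $R\geqslant 1$ there is $G\geqslant\max\{2,1/\eta\}$ such that a general curve of genus $G$ has property $P(\eta,R)$.
\end{lemma}

\begin{proof}
Give the unit disc the metric $4|dz|^2/(1-|z|^2)^2$, and choose $\rho<1$ with $-\log(1-\rho^2)=1/\eta$. Surface groups are residually finite, so there are compact hyperbolic surfaces with arbitrarily large injectivity radius. Choose one, $T$, of genus $G\geqslant1/\eta$, whose injectivity radius exceeds the hyperbolic radius of $\{|z|<\rho\}$.

Let $\CE$ be a stable bundle on $T$ of rank $r$ and slope $\lambda(G-1)$, where $\lambda\leqslant1$. By \cite{NS65}, $\CE$ has a Hermitian metric of constant central curvature. Uniformize $T$ so that $0$ maps to a given point $x$. The pullback of $\CE$ is then a trivial bundle with the metric $|s|^2=\|s(z)\|^2(1-|z|^2)^\lambda$. Since $\|s(z)\|^2$ is subharmonic, every $s\in H^0(T,\CE)$ satisfies
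\[
\int_T|s|^2\,dA\ \geqslant\ |s(x)|^2\int_{|z|<\rho}\frac{4\,d^2z}{1-|z|^2}\ =\ \frac{4\pi}{\eta}\,|s(x)|^2 .
\]
Evaluation at $x$ has rank at most $r$, so an orthonormal basis $(s_i)$ satisfies $\sum_i|s_i(x)|^2\leqslant r\eta/4\pi$. Integrating over $T$, which has area $4\pi(G-1)$, gives $h^0(T,\CE)\leqslant\eta rG$.

The condition on $T$ is open in the Euclidean topology. Hence the constructible set of curves failing $P(\eta,R)$ is not Zariski dense.
\end{proof}

\subsection{Deformation of curves}

A \textit{family of curves} on $X$ consists of a smooth irreducible variety $M$, a smooth projective morphism $\pi\colon U\to M$ with connected fibres of genus $g$, and a morphism $F\colon U\to X$ that is non-constant on each fibre. We freely replace $M$ by an irreducible variety \'etale over it, and we call this \textit{shrinking} $M$. A dominant family lifts to any resolution of $X$ after shrinking. The family \textit{passes through $k$ general points} if the $k$-fold fibre power of $U$ over $M$ dominates $X^k$.

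Let $X$ be smooth, and let $f\colon C\to X$ be the member over a general point $t\in M$. Its normal sheaf is $N_f=f^*T_X/T_C$, and $(N_f)_{tf}$ denotes the torsion-free quotient. There is a natural map $T_tM\to H^0(C,N_f)$. By generic smoothness, the family passes through $k$ general points if and only if $T_tM$ surjects onto the sum of the fibres of $N_f$ at $k$ general points of $C$. For the same reason, the Kodaira--Spencer map $T_tM\to H^0(N_f)\to H^1(T_C)$ has corank $\delta(M)$. The long exact sequence therefore gives
\begin{equation}\label{eq: h1}
h^1(C,f^*T_X)\leqslant\delta(M)+h^1(C,N_f).
\end{equation}

The next lemma improves a family by fixing the images of some points.

\begin{lemma}\label{fixing}
Let $F\colon U\to X$ be a family of curves on a smooth $d$-fold, let $V_0\subset T_M$ be a subbundle, and let $k\geqslant1$. After shrinking $M$, there is a morphism $u\colon M\to X^j$ with $j\leqslant dk$ such that $V=V_0\cap\ker du$ has the following properties.
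\begin{itemize}
\item $V$ is a subbundle of $V_0$ of corank at most $d^2k$.
\item The subsheaf $\CE_t\subset(N_{f_t})_{tf}$ generated by $V_t$ has rank independent of $t\in M$.
\item $V_t$ surjects onto the sum of the fibres of $\CE_t$ at $k$ general points.
\end{itemize}
\end{lemma}

\begin{proof}
We work on the geometric generic fibre and then spread out, so points of the curve become sections of $\pi$. Suppose that $V_0,\dots,V_{i-1}$ have been defined and generate subsheaves $\CE_0\supset\dots\supset\CE_{i-1}$ of $(N_f)_{tf}$. Choose a new point $p_i$ at which all of these are subbundles, and put $V_i=V_{i-1}\cap\ker d(F\circ p_i)$. The sections coming from $V_i$ vanish at $p_1,\dots,p_i$.

The ranks of the $\CE_i$ are non-increasing and less than $d$. So $\rk\CE_j=\rk\CE_{j+k}$ for some $j\leqslant dk$. For $j<i\leqslant j+k$, the space $V_{i-1}$ surjects onto $\CE_{i-1}|_{p_i}=\CE_j|_{p_i}$ and vanishes at the earlier points. Hence $V_j$ surjects onto $\bigoplus_{i=j+1}^{j+k}\CE_j|_{p_i}$. Take $u=(F\circ p_1,\dots,F\circ p_j)$.
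\end{proof}

\subsection{Slopes on the target}

Let $Y$ be smooth and projective, and let $\alpha$ be the class of the curves in a dominant family on $Y$. The slope of a torsion-free sheaf $\CR$ is $c_1(\CR)\cdot\alpha/\rk\CR$. By \cite[Sections 2 and 4]{GKP16}, Harder--Narasimhan filtrations exist for this slope, and $\mu^{\min}$ is additive on tensor products modulo torsion.

\begin{lemma}\label{quotient}
Let $\CR$ be a torsion-free quotient of $T_Y$ of rank $r$. If a member $f\colon C\to Y$ meets the locus where $\CR$ is locally free, then
\[
c_1(\CR)\cdot\alpha\geqslant r(g-1)-h^1(C,f^*T_Y).
\]
\end{lemma}

\begin{proof}
The bundle $(f^*\CR)_{tf}$ is a quotient of $f^*T_Y$ of rank $r$. By Riemann--Roch, its degree is at least the right hand side. Its determinant maps non-trivially to $f^*\det\CR$.
\end{proof}

\section{Curves with many moduli}\label{section: tails}

In this section we prove Theorem \ref{bundles} by degeneration. A \textit{tail} of a stable curve is a smooth component meeting the rest of the curve in a single point.

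\subsection{Degeneration to general tails}

\begin{theorem}\label{tails}
Let $0<\eta<1/3$ and $G\geqslant2$, and let $\CU\subset M_G$ be a dense open subset. There is $\beta_1>0$ such that, for all large $g$, every closed subvariety $Z\subset\Mbar_g$ of codimension $\kappa\leqslant\beta_1g$ contains a curve with $t$ tails belonging to $\CU$, where $tG\geqslant(1-3\eta)g$.
\end{theorem}

The proof uses Diaz's theorem \cite{Dia84}: for $\gamma\geqslant 2$, a complete subvariety of $M_\gamma$ has dimension at most $\gamma-2$. It also uses the Bourgain--Tzafriri restricted invertibility theorem in the following form.

\begin{theorem}[\cite{SS12}]\label{restricted}
Let $v_1,\dots,v_N\in\BR^b$ satisfy $\sum v_iv_i^{T}=I$, and let $0<\eta<1$. There is a set $A$ of at least $\lfloor(1-\eta)^2b\rfloor$ indices such that, for all real numbers $x_i$,
\[
\Bigl\|\sum_{i\in A}x_iv_i\Bigr\|^2\geqslant\frac{\eta^2b}{N}\sum_{i\in A}x_i^2 .
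\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{tails}]
We may assume $\kappa\leqslant g/2$.

\smallskip
\noindent\textbf{Step 1: a curve whose dual graph has many cycles.}
Choose $C_0\in Z$ with as many nodes as possible. Let $\Gamma$ be its dual graph, and let $g_v$ be the geometric genera of its components. By maximality, $Z$ meets the stratum of curves with dual graph $\Gamma$ in a complete set. A component of the preimage of this set in $\prod_vM_{g_v,n_v}$ is complete and has codimension at most $\kappa$.

Forget the marked points and the rational components, keeping only the $j$-invariant when $g_v=1$. The image is again complete of codimension at most $\kappa$. By Diaz's theorem, its projection to the factor indexed by $v$ has codimension at least $2g_v-1\geqslant g_v$; this is also true when $g_v=1$. Thus $\sum g_v\leqslant\kappa$, and the first Betti number $b$ of $\Gamma$ is at least $g-\kappa$.

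\smallskip
\noindent\textbf{Step 2: a curve with few components and many self-nodes.}
A \textit{self-node} is a node whose branches lie on the same component. Orient the edges of $\Gamma$, and regard them as an orthonormal basis of a Euclidean space. Let $v_e$ be the orthogonal projection of the edge $e$ to the cycle space $H_1(\Gamma,\BR)$. There are at most $3g$ edges, so Theorem \ref{restricted} gives a set $A$ of edges with
\[
|A|\geqslant(1-\eta)^2(g-\kappa)-1,\qquad
\Bigl\|\sum_{e\in A}x_ev_e\Bigr\|^2\geqslant\frac{\eta^2}{6}\sum_{e\in A}x_e^2 .
\]

In the versal deformation space of $C_0$, the locus where the nodes in $A$ persist is smooth. The preimage of $Z$ meets it in codimension at most $\kappa$. Hence $Z$ contains a deformation $C_1$ of $C_0$ whose set of nodes is $A\sqcup A'$ with $|A'|\leqslant\kappa$. The irreducible components of $C_1$ correspond to the connected components of the graph $\Gamma\setminus(A\cup A')$.

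Let $\Sigma$ be one of these connected components, and let $y$ be the coboundary of its indicator function. Then $y_e=\pm1$ if $e$ leaves $\Sigma$, and $y_e=0$ otherwise. Since $y$ is orthogonal to the cycle space, $\sum_Ay_ev_e=-\sum_{A'}y_ev_e$. Orthogonal projection does not increase norms, so
\[
\frac{\eta^2}{6}\,\#\{e\in A\text{ leaving }\Sigma\}\leqslant\#\{e\in A'\text{ leaving }\Sigma\}.
\]
Summing over $\Sigma$, at most $6\kappa/\eta^2$ nodes in $A$ join different components of $C_1$. The same inequality with $A'$ replaced by the empty set shows that $\Gamma\setminus A$ is connected. Therefore $C_1$ has at most $\kappa+1$ components, and its number $\ell$ of self-nodes satisfies
\[
\ell\geqslant(1-\eta)^2(g-\kappa)-1-6\kappa/\eta^2 .
\]

\smallskip
\noindent\textbf{Step 3: collecting self-nodes.}
On each component of $C_1$ set aside two self-nodes, or all of them if there are fewer than two. Also set aside the nodes joining different components. Let $D_v$ be the components of the normalization, marked by the preimages of the nodes set aside. Each $D_v$ is a stable pointed curve.

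Keep the $D_v$ fixed, and let the preimages of the other nodes move. They are parametrized by an open subset of a product $\Pi=\prod_vD_v^{2j_v}$, where $\sum j_v\geqslant\ell-2(\kappa+1)$. Let $Z'$ be a component of the locus in this open subset where the glued curve lies in $Z$. It has codimension at most $\kappa$. Its closure in $\Pi$ therefore surjects onto a product of all but at most $\kappa$ of the factors. Call the corresponding coordinates \textit{free}.

Divide the nodes whose two coordinates are both free into blocks of $G$ nodes on a common component, discarding fewer than $G$ nodes per component. For each block choose an unmarked point $x$ on its component, with different points for different blocks. There is a point of the closure of $Z'$ at which the $2G$ coordinates of each block equal the chosen point $x$, and the other free coordinates avoid all the chosen points. The non-free coordinates hit at most $\kappa$ of the chosen points.

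Approach this point along a curve in $Z'$, take the limit as stable pointed curves, and glue. We obtain a curve $C_2\in Z$. At each chosen point that was not hit, a tree of rational curves is attached, and it carries exactly the $2G$ points of the block. After gluing, this tree becomes a subcurve of arithmetic genus $G$ attached at one node. The number $t_0$ of such subcurves satisfies
\[
t_0\geqslant\frac{\ell-3\kappa-2}{G}-(\kappa+1)-\kappa .
\]

\smallskip
\noindent\textbf{Step 4: making the tails general.}
By Step 3, the preimage of $Z$ under the gluing map
\[
\Mbar_{g-t_0G,\,t_0}\times(\Mbar_{G,1})^{t_0}\longrightarrow\Mbar_g
\]
is non-empty. A component of it has codimension at most $\kappa$, so it surjects onto each of at least $t=t_0-\kappa$ factors $\Mbar_{G,1}$. At a general point of this component, these $t$ subcurves are smooth and belong to $\CU$. Finally,
\[
tG\geqslant\ell-3\kappa-2-G(3\kappa+1),
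\]
which is at least $(1-3\eta)g$ when $\beta_1$ is small and $g$ is large in terms of $\eta$ and $G$.
\end{proof}

\subsection{Sections of vector bundles}

\begin{proof}[Proof of Theorem \ref{bundles}]
We may assume $\epsilon<1$. Put $\eta=\epsilon/26$. Take $G$ from Lemma \ref{bergman}, and let $\CU\subset M_G$ be a dense open set of curves with property $P(\eta,R)$. By Theorem \ref{tails}, the closure $Z\subset\Mbar_g$ of the given subvariety contains a curve $C_0$ with $t$ tails in $\CU$, where $g-tG\leqslant3\eta g$. The rest of $C_0$ is a stable $t$-pointed curve of genus $g-tG$. So $C_0$ has at most $3(g-tG)+2t$ nodes.

Suppose that the general curve of $Z$ fails $P(\epsilon,R)$. Then $C_0$ has a one-parameter smoothing inside $Z$ whose generic fibre carries a semistable bundle of rank $r\leqslant R$ with $\chi\leqslant0$ and $h^0>\epsilon gr$. After a finite base change, this bundle has a flat limit $\CE_0$ on $C_0$ which is torsion-free of uniform rank $r$ and semistable for the canonical polarization \cite{Pan96}. In particular, $h^0(\CE_0)>\epsilon gr$, and every subsheaf of $\CE_0$ has $\chi\leqslant0$.

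Let $\nu$ be the normalization of $C_0$, and let $D$ be the reduced preimage of the nodes. Put $\CE'=(\nu^*\CE_0)_{tf}(-D)$. Then $\nu_*\CE'$ is a subsheaf of $\CE_0$ of colength at most $2r$ at each node. On a component of the normalization of genus $\gamma$, every subsheaf of $\CE'$ has $\chi\leqslant0$, so $\mu^{\max}\leqslant\gamma-1$. Thus $\CE'$ has at most $r\gamma$ independent sections on that component, and at most $\eta rG$ on a tail in $\CU$. Using $t\leqslant g/G\leqslant\eta g$, we get
\[
\frac{h^0(\CE_0)}{r}\leqslant\eta g+(g-tG)+2\bigl(3(g-tG)+2t\bigr)\leqslant26\eta g=\epsilon g,
\]
a contradiction.
\end{proof}

\section{Obstructed families}\label{section: obstructed}

By Serre duality, $H^1(C,N_f)$ is dual to $\Hom(N_f,K_C)$. A homomorphism $\varphi\colon N_f\to K_C$ sends each tangent vector of the family to a holomorphic form on $C$. In this section we show that, for a family of small defect, these forms span a space whose dimension is bounded in terms of $n$ alone.

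\subsection{The Set-up}

Fix $n$, and put
\[
\epsilon=\frac1{200n^3},\qquad k=\lfloor2n\epsilon g\rfloor+1 .
\]
Take $\beta_1$ and $g_1$ from Theorem \ref{bundles} with $R=2n$. Put $\beta_0=\min\{\beta_1,1/20\}$ and $g_0=\max\{g_1,400n^2\}$. Throughout this section $g\geqslant g_0$, so that $4n^2k\leqslant g/20$.

\begin{definition}
A smooth curve of genus $g$ is \textit{good} if it has property $P(\epsilon,2n)$ and its gonality is at least $9g/20$.
\end{definition}

Curves of gonality $d$ depend on at most $2g+2d-5$ moduli. Together with Theorem \ref{bundles}, this shows that the general curve in a family of defect at most $\beta_0g$ is good.

\begin{lemma}\label{positive}
Let $C$ be good, and let $\CE\neq0$ be a bundle of rank at most $2n$ whose sections surject onto the sum of its fibres at $k$ points. Then $\mu^{\min}(\CE)>g-1$ and $h^1(C,\CE)\leqslant g/10$.
\end{lemma}

\begin{proof}
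The last Harder--Narasimhan quotient of $\CE$ has at least $k>2n\epsilon g$ independent sections, so its slope exceeds $g-1$. Now apply $P(\epsilon,2n)$ to $\CE^\vee\otimes K_C$.
\end{proof}

\subsection{Linear series of small degree}

The curves in the next proposition may have defect larger than $g$. This is needed because the subfamilies constructed below can have codimension about $g$.

\begin{prop}\label{span}
Let $Y$ be a projective variety of dimension at most $n$, and let $\psi\colon Y\to\BP^N$ be a morphism. Suppose that a family of curves on $Y$ satisfies the following conditions:
\begin{itemize}
\item it passes through $k$ general points and has defect at most $11g/10$;
\item the members with good domain are Zariski dense;
\item $\psi^*\CO(1)$ has degree at most $2g$ on the members.
\end{itemize}
Then for every member $f\colon C\to Y$, the subspace of $\BC^{N+1}$ spanned by $\psi(f(C))$ has dimension at most $70n^6$.
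\end{prop}

\begin{proof}
The conclusion is a closed condition on the member. So we may shrink the family, assume that $Y$ is smooth, and take $f$ general with good domain. Let $\alpha=f_*[C]$. Lemma \ref{positive}, applied to $(N_f)_{tf}$, and \eqref{eq: h1} give $h^1(f^*T_Y)\leqslant6g/5$. By Lemma \ref{quotient}, every torsion-free quotient of $T_Y$ of rank at least two has slope at least $g-1-3g/5\geqslant g/3$. Let $\CF\subset T_Y$ be the step of the Harder--Narasimhan filtration consisting of the slopes $\geqslant g/3$. Then
\[
\rk(T_Y/\CF)\leqslant1 .
\]

Let $\CB_0=\psi^*\CO(-1)\subset\CO_Y^{N+1}$. Inductively, let $\CB_{j+1}$ be the saturation of the subsheaf generated by $\CB_j$ and the derivatives of its sections along $\CF$. The sequence stabilizes at a subsheaf $\CB$. Put $\CB_{-1}=0$ and $r_j=\rk(\CB_j/\CB_{j-1})$. Differentiation induces $\CO_Y$-linear, generically surjective maps
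\[
\CF^{\otimes j}\otimes\CB_0\longrightarrow\CB_j/\CB_{j-1}.
\]
Hence $r_j\leqslant n^j$, and each non-zero $\CB_j/\CB_{j-1}$ has slope at least $jg/3-2g$. As $\CB$ is a subsheaf of a trivial bundle,
\[
0\geqslant c_1(\CB)\cdot\alpha\geqslant\frac g3\sum_j(j-6)r_j .
\]
The negative terms of the sum add up to at least $-21n^5$. Therefore
\begin{equation}\label{eq: B}
\rk\CB\leqslant7n^6+21n^5\leqslant28n^6,\qquad -c_1(\CB)\cdot\alpha\leqslant7n^5g .
\end{equation}

The sheaf $\CB$ defines a rational map $q$ from $Y$ to a Grassmannian. Since $\CB$ is preserved by differentiation along $\CF$, the differential of $q$ vanishes on $\CF$. So the image of $q$ has dimension at most one. The morphism $q\circ f$ defines a subbundle $\CB_C\subset\CO_C^{N+1}$ which contains $f^*\CB_0$ and satisfies $-\deg\CB_C\leqslant7n^5g$. If $q\circ f$ is constant, the span of $\psi(f(C))$ has dimension at most $\rk\CB$, and we are done.

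Otherwise, the general member is a cover of some degree $d$ of one fixed smooth curve $D$, the normalization of the image of $q$. Let $\gamma$ be the genus of $D$. Such covers are determined up to finitely many choices by their branch points. Comparing with the defect gives
\[
2g-2-d(2\gamma-2)\geqslant3g-3-\frac{11g}{10},\qquad\text{so}\qquad d(\gamma-1)\leqslant\frac g{20}+\frac12 .
\]
On the other hand, $C$ has gonality at most $d(\gamma+1)$, so $d(\gamma+1)\geqslant9g/20$. Subtracting, we find $d\geqslant g/6$.

Now $\CB_C$ is the pullback of a subbundle $\CB_D\subset\CO_D^{N+1}$, and \eqref{eq: B} gives $\deg\CB_D^\vee\leqslant42n^5$. The bundle $\CB_D^\vee$ is globally generated. So the fibres of $\CB_D$ span a space of dimension at most $h^0(\CB_D^\vee)\leqslant\deg\CB_D^\vee+\rk\CB_D\leqslant70n^6$.
\end{proof}

\subsection{Algebraicity}

We will apply Proposition \ref{span} to the Zariski closure of an analytic family. The next lemma controls its dimension.

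\begin{lemma}\label{algebraic}
Let $U_S\to S$ be a holomorphic family of smooth compact connected curves over a polydisc, and let $C$ be the fibre over a point $t$. Let $\Psi$ be a holomorphic map of generic rank $s$ from $U_S$ to a smooth projective variety, non-constant on $C$. Suppose that the subsheaf $\CE\subset(N_{\Psi|_C})_{tf}$ generated by $T_tS$ has rank $s-1$, and that $\CE=0$ or $\mu^{\min}(\CE)>0$. Then the Zariski closure $Y$ of $\Psi(U_S)$ has dimension $s$.
\end{lemma}

\begin{proof}
Let $L$ be ample on $Y$. A non-zero section of $L^d$ pulls back to a non-zero section on $U_S$, which vanishes along $C$ to some finite order $j$. Its leading term is a section of $\Sym^j(T_t^\vee S)\otimes L^d|_C$.

Near a general point of $C$, the map $\Psi$ is a submersion onto an $s$-dimensional manifold in which $C$ is embedded with normal bundle $\CE$. So the leading term lies in the subbundle $\Sym^j\CE^\vee\otimes L^d|_C$, generically and hence everywhere. Filtering by $j$ gives
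\[
h^0(Y,L^d)\leqslant\sum_{j\geqslant0}h^0(C,\Sym^j\CE^\vee\otimes L^d|_C).
\]
By the slope hypothesis, only the terms with $j=O(d)$ are non-zero. The corresponding bundles have total rank $O(d^{s-1})$ and slopes at most $O(d)$. Hence $h^0(Y,L^d)=O(d^s)$ and $\dim Y\leqslant s$. The reverse inequality is clear.
\end{proof}

\subsection{The contact form of an obstruction}

Let $F\colon U\to X$ be a family whose general member is obstructed. After shrinking $M$, there is a homomorphism
\[
\varphi\colon F^*T_X\longrightarrow\omega_{U/M}
\]
which is non-zero on every fibre and vanishes on the image of $T_{U/M}$. The composite $\varphi\circ dF$ factors through $\pi^*T_M$. It therefore defines linear maps
\[
\theta_t\colon T_tM\longrightarrow H^0(U_t,K_{U_t}),
\]
whose rank we may assume to be a constant $h$.

\begin{prop}\label{rank}
If $X$ is smooth and projective of dimension at most $n$, and $\delta(M)\leqslant\beta_0g$, then $h\leqslant70n^6$.
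\end{prop}

\begin{proof}
We may assume that $h>0$ and that every fibre is good.

\smallskip
\noindent\textbf{Step 1: lifting the family.}
Let $Z$ be the projective bundle of rank one quotients of $T_X$. The tautological quotient defines the standard contact form $\vartheta\colon T_Z\to\CO_Z(1)$. On its kernel $\CD$, of rank $2\dim X-2$, the form $d\vartheta\colon\bigwedge^2\CD\to\CO_Z(1)$ is well defined and non-degenerate.

After shrinking $M$, the image of $\varphi$ is a line bundle. It defines a lift $\widehat F\colon U\to Z$ such that $\widehat F^*\CO_Z(1)$ has degree at most $2g-2$ on the fibres. Put $\theta=\widehat F^*\vartheta$; this is the form $\varphi\circ dF$. In local coordinates $t_i$ on $M$ and $z$ along the fibres, and in a local trivialization of $\CO_Z(1)$, we can write
\[
\theta=\sum_ia_i(z,t)\,dt_i .
\]

Let $V_0\subset T_M$ be the subbundle with fibres $\ker\theta_t$. It has corank $h\leqslant g$. Fix $t$ and put $C=U_t$. Let $\Lambda\subset\widehat F^*\CD|_C$ be the saturation of the image of $T_C$. If $v\in V_{0,t}$ and $\tilde v$ is a lift of $v$ at a point of $C$, then $\theta(\tilde v)=0$ and
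\[
d\theta(\partial_z,\tilde v)=\partial_z\Bigl(\sum_ia_iv_i\Bigr)=0 .
\]
So the normal section of $\widehat F|_C$ defined by $v$ lies in $W=\Lambda^\perp/\Lambda$. This is a bundle of rank at most $2n-4$, with a symplectic form taking values in a line bundle $Q$ of degree at most $2g-2$.

\smallskip
\noindent\textbf{Step 2: a foliation on which $\theta$ vanishes.}
Apply Lemma \ref{fixing} to $\widehat F$, $V_0$ and $k$. We obtain $V=V_0\cap\ker du$, whose corank in $T_M$ is at most $g+4n^2k\leqslant21g/20$. Let $\CE_t\subset W$ be the subsheaf generated by $V_t$. If it is non-zero, Lemma \ref{positive} gives
\[
\mu^{\min}(\CE_t)>g-1>\mu^{\max}(\CE_t^\vee\otimes Q).
\]
Hence the map $\CE_t\to\CE_t^\vee\otimes Q$ induced by the symplectic form is zero. Thus $\CE_t$ is isotropic, and $s=1+\rk\CE_t$ is at most $n-1$.

Let $v,w$ be local sections of $V$, with local lifts $\tilde v,\tilde w$ to $U$. Since $\theta(\tilde v)=\theta(\tilde w)=0$, isotropy gives
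\[
\theta([\tilde v,\tilde w])=-d\theta(\tilde v,\tilde w)=0 .
\]
So $[v,w]$ lies in $V_0$. It also lies in $\ker du$. Therefore $V$ is involutive.

\smallskip
\noindent\textbf{Step 3: extending the linear series along a leaf.}
After shrinking $M$, the form $\theta$ spans a line subbundle $\CA\subset\pi^*\Omega_M$, in the sense that $\CA$ is the saturation of its image. The dual of $\CA$ has degree at most $2g-2$ on the fibres.

By the Frobenius theorem, a small analytic open subset of $M$ is a product $S\times S'$ of polydiscs whose slices $S\times\{y\}$ are leaves of $V$. Fix one slice, again denoted by $S$, and let $U_S\to S$ be the restricted family. If $y_0,\dots,y_N$ are coordinates on $S'$, then locally $\theta=\sum b_i\,dy_i$. So $\CA$ defines a holomorphic map
\[
\psi=[b_0:\dots:b_N]\colon U_S\longrightarrow\BP^N .
\]
On each fibre, $\psi$ has degree at most $2g-2$, and its image spans a vector space of dimension exactly $h$.

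For a vector $\xi$ tangent to $U_S$, the contraction of $d\theta$ with $\xi$ equals $\sum\xi(b_i)\,dy_i$. The form $d\theta$ is pulled back from $Z$. Hence, wherever $\theta\neq0$, the condition $d\widehat F(\xi)=0$ implies $d\psi(\xi)=0$. It follows that the differentials of $\widehat F|_{U_S}$ and of
\[
\Psi=(\widehat F,\psi)\colon U_S\longrightarrow Z\times\BP^N
\]
have the same kernel at a general point of each fibre. So $\Psi$ has generic rank $s$. Moreover, for $t\in S$, the subsheaf of $(N_{\Psi|_{U_t}})_{tf}$ generated by $V_t$ is isomorphic to $\CE_t$. Indeed, both are torsion-free quotients of $V_t\otimes\CO_{U_t}$ with the same generic kernel. By Lemma \ref{algebraic}, the Zariski closure $Y$ of $\Psi(U_S)$ has dimension $s$.

\smallskip
\noindent\textbf{Step 4: conclusion.}
Embed the fibres of $U_S$ tricanonically in $\BP^{5g-6}$. The graphs of $\Psi$ on the fibres give a holomorphic map from $S$ to the Hilbert scheme of $\BP^{5g-6}\times Y$. A dense open subset of the Zariski closure of its image is the base of an algebraic family of curves on $Y$.

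The members coming from $S$ are Zariski dense in this family and have good domains. The family passes through $k$ general points of $Y$, because $\dim Y=s$ and $V_t$ surjects onto $k$ general fibres of $\CE_t$. Its defect is at most $\delta(M)+21g/20\leqslant11g/10$. Proposition \ref{span}, applied to the projection $Y\to\BP^N$, gives $h\leqslant70n^6$.
\end{proof}

\section{Irreducible components}\label{section: components}

\subsection{Proof of Main Theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that a family passes through $j$ general points and that its general member is obstructed. Choose $\varphi$ as in Section \ref{section: obstructed}; this construction makes sense in any genus. The space $T_tM$ surjects onto the fibres of $N_f$ at $j$ general points, and $\varphi$ is non-zero at these points. So the image of $\theta_t$ surjects onto $j$ fibres of $K_C$, and $h\geqslant j$.

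Since $h\leqslant g$, we conclude that
\begin{equation}\label{eq: small genus}
\text{every family through $g+1$ general points is generically unobstructed.}
\end{equation}
Put $m=\max\{g_0,70n^6+1\}$. The vanishing of $H^1(C,N_f)$ follows from \eqref{eq: small genus} if $g<g_0$, and from Proposition \ref{rank} if $g\geqslant g_0$. The bound on $h^1(C,f^*T_X)$ is then \eqref{eq: h1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Put $\beta=\beta_0/2$. Let $l=m$ if $n^2m\leqslant\beta g$, and let $l=g+1$ otherwise. In both cases $l$ is bounded in terms of $n$. Choose $c$, depending only on $n$, with $c\geqslant n^2l$ and $c\geqslant n^2m/\beta$.

Replace $M$ by a family whose base is \'etale over its reduced structure. If $M$ is a component, first remove its intersections with the other components. Apply Lemma \ref{fixing} with $V_0=T_M$ and with $l$ in place of $k$. Let $M'$ be a component of a general fibre of $u$. It has codimension at most $n^2l$ and tangent bundle $V|_{M'}$. So it sweeps out a subvariety $Y$ of dimension $1+\rk\CE_t$, and it passes through $l$ general points of $Y$.

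If $n^2m\leqslant\beta g$, then $\delta(M')\leqslant\beta g+n^2m\leqslant\beta_0g$, and Theorem \ref{main} applied to $\widetilde Y$ gives (i). Otherwise (i) follows from \eqref{eq: small genus}.

Let $\tilde f$ be the lift of a general member of $M'$. By (i), $M_g(\widetilde Y)$ is smooth at $[\tilde f]$ of dimension $\chi(N_{\tilde f})$. Therefore
\[
\dim M-c\leqslant\dim M'\leqslant\chi(N_{\tilde f}).
\]
Conversely, distinct deformations of $\tilde f$ give distinct maps to $X$. If $M$ is a component, these maps lie in $M$, so $\dim M\geqslant\chi(N_{\tilde f})$. This proves (ii).

Finally, let $g\geqslant c$. Theorem \ref{main} gives $h^1(\tilde f^*T_{\widetilde Y})\leqslant g/20$ on any resolution. By Lemma \ref{quotient}, every non-zero torsion-free quotient of $T_{\widetilde Y}$ has positive degree on $C$. Choose the resolution so that the maximal rationally connected fibration is a morphism $p\colon\widetilde Y\to B$ to a smooth projective variety. If $\dim B>0$, then $K_B$ is pseudo-effective by \cite{GHS03,BDPP13}. The image of $T_{\widetilde Y}\to p^*T_B$ then has degree at most $-p^*K_B\cdot C\leqslant0$, a contradiction. This proves (iii).
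\end{proof}

\subsection{Del Pezzo manifolds and complete intersections}

\begin{proof}[Proof of Corollary \ref{delPezzo}]
Take $Y$ from Theorem \ref{structure}. If $Y=X$ we are done, so let $s=\dim Y<n$. Suppose that $a(Y,H)\leqslant s-1$. Every component has at least the expected dimension, so \eqref{eq: fujita} gives
\[
(n-1)e+(3-n)(g-1)\leqslant\dim M\leqslant(s-1)e+(3-s)(g-1)+c .
\]
Hence $e\leqslant g-1+c$, and then $\dim M\leqslant2(g-1)+nc$. For large $g$ this contradicts $\dim M\geqslant3g-3-\beta g$. This proves the first statement.

Now let $n=3$ and $H^3\in\{4,5\}$, and suppose that the general member of $M$ does not cover a rational curve. Then $Y$ is a rational surface with $a(Y,H)>1$. By \cite[Theorem 2.15 and Proposition 2.17]{FO26}, we may take $\widetilde Y$ to be the pullback of the universal line along a non-constant map from $\BP^1$ to the Fano surface of lines.

If $H^3=4$, the Fano surface is abelian \cite[Theorem 2.3]{FO26}, so there is no such map. If $H^3=5$, the Fano surface is $\BP^2$ with Pl\"ucker class $\CO(5)$ \cite[Section 3.3]{FO26}, so $H^2\geqslant5$ on $\widetilde Y$. Writing $\ell$ for the class of a ruling, we have $-K_{\widetilde Y}=2H-(H^2-2)\ell$. The curve $C$ is good and does not map into a ruling, so $\ell\cdot C\geqslant9g/20$. Theorem \ref{structure}(ii) gives
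\[
\dim M\leqslant2e-\frac{27g}{20}+g-1+c<2e
\]
for large $g$, which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{irreducible}]
We may assume $c\geqslant n$. Put $\rho=\iota e+n(1-g)$ and $c'=\tau(c+2)$.

Let $C$ be general and $0\leqslant e'\leqslant e$. We claim that each component of the locus in $\Mor(C,X,e')$ where $H^1(f^*T_X)\neq0$ has dimension at most
\begin{equation}\label{eq: nonfree}
a^+(Y)e'-(g-1)\dim Y+c
\end{equation}
for some subvariety $Y\neq X$. For $e'=0$, take $Y$ to be a point. For $e'>0$, the component comes from an irreducible closed subset $M\subset M_g(X)$ of defect zero on which $H^1(f^*T_X)\neq0$. By \eqref{eq: h1} and semicontinuity, all members of $M$ are obstructed. So the subvariety $Y$ of Theorem \ref{structure} is not $X$. Subtracting $3g-3$ from \eqref{eq: fujita} proves the claim.

Write $X\subset\BP^N$, with equations of degrees $d_i$. Since $e\geqslant2g-1$, the spaces $\BP(H^0(C,L)^{N+1})$ form a projective bundle over $\Pic^e(C)$. The equations of $X$ define a section of a vector bundle of rank $\sum(d_ie+1-g)$ on it. Let $\mathcal Q$ be the zero scheme. Every component of $\mathcal Q$ has dimension at least $\rho$, and $\Mor(C,X,e)$ is the open subscheme of tuples without common zeros.

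The tuples with a base divisor of degree $j$ are parametrized by $\Sym^jC\times\Mor(C,X,e-j)$. The part of this stratum where $H^1(f^*T_X)=0$ has dimension at most $\rho-(\iota-1)j$. By \eqref{eq: nonfree}, each component of the remaining part has dimension at most
\[
a^+(Y)e-(g-1)\dim Y+c\ \leqslant\ \rho-(\iota-a^+(Y))(e-\tau g)+c\ \leqslant\ \rho-2,
\]
where we used $\iota-a^+(Y)\geqslant1/\tau$. So $\mathcal Q$ is a local complete intersection of dimension $\rho$ that is smooth in codimension one. Hence it is normal, and $\Mor(C,X,e)$ is dense in it.

Taking $Y$ to be a point in the last display gives $\rho>e\geqslant g$. Thus each fibre of $\mathcal Q\to\Pic^e(C)$ is cut out in a projective space by fewer equations than the dimension of that space. The fibres are therefore non-empty and connected. So $\mathcal Q$ is connected and normal, and hence irreducible.
\end{proof}

\end{document}
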